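\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathbb U_0}
\newcommand{\cL}{\mathcal L}
\newcommand{\half}{\tfrac12}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The empty link is never in the kernel of the Gilmer--Masbaum map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $SO_3$ Witten--Reshetikhin--Turaev invariants of every closed oriented $3$-manifold are non-zero for a set of levels of positive lower density. In particular, the Gilmer--Masbaum evaluation map never vanishes on the empty link. This follows from a rigidity theorem: a linear relation between the invariants of closed manifolds that holds at almost all roots of unity holds at every level $r\geq3$. We show that an exceptional level would produce a closed connected surface of Euler characteristic greater than $2$.
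\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected oriented $3$-manifold, and let $S(M)$ be its Kauffman bracket skein module over $\Q(A)$. This vector space has finite dimension \cite{GJS}. Spanning sets are obtained from skein relations, but to show that a skein is non-zero one needs linear forms on $S(M)$. The Witten--Reshetikhin--Turaev invariants $RT_\xi(M,L)$ are the most natural source of such forms.

\subsection{The evaluation map}

Write $\U$ for the set of roots of unity of even order greater than $2$, and $\C^{\U}_{\rm a.e.}$ for the space of complex functions on $\U$, two functions being identified when they agree outside a finite set.

\begin{definition}[\cite{GM,Kit}]
The \emph{evaluation map} $ev_M\colon S(M)\to\C^{\U}_{\rm a.e.}$ is the $\Q(A)$-linear map sending a framed link $L$ to the function $\xi\mapsto RT_\xi(M,L)$.
\end{definition}

For the product of a surface and a circle, the lower bound on $\dim S(M)$ given by this map is sharp \cite{Gil,GM,DW}. Kitaeff \cite{Kit} showed that for some torus bundles it is not: $ev_M$ has a kernel inside a single graded subspace. This raises the question of how large the kernel can be, and first of all whether it can contain the empty link. In other words, can the quantum invariants of a closed $3$-manifold vanish at all large levels? We show that they cannot.

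\subsection*{Levels}

The \emph{level} of $\xi\in\U$ is the order $r$ of $\xi^4$. Either $\xi$ has order $4r$, and we say that it is of \emph{type $SU_2$}, or $r$ is odd and $\xi$ has order $2r$, and it is of \emph{type $SO_3$}. If $M$ is obtained by surgery on a framed link $\cL$ and $r\geq3$, then $RT_\xi(M,\emptyset)$ is a non-zero multiple of the invariant
\[
\theta_\xi(M)=\frac{\langle\cL(\omega)\rangle}{\langle U_+(\omega)\rangle^{b_+}\langle U_-(\omega)\rangle^{b_-}}
\]
of \cite{BHMV}. Here the brackets are taken at $A=\xi$, $\omega$ is the Kirby colour, $U_\pm$ is the $\pm1$-framed unknot, and $b_\pm$ count the positive and negative eigenvalues of the linking matrix.

\subsection*{Earlier results}

For homology spheres, congruences answer our question.

\begin{theorem}[\cite{Mur}]
If $M$ is a rational homology sphere and $r$ is an odd prime not dividing $|H_1(M,\Z)|$, the $SO_3$ invariants of $M$ at level $r$ are non-zero.
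\end{theorem}

\begin{theorem}[\cite{Hab}]
The invariants of an integral homology sphere at infinitely many prime levels determine its invariants at all levels.
\end{theorem}

The same kind of argument applies to some manifolds with $b_1>0$ \cite{CM}, but it needs an explicit non-zero leading term, which is not available in general. Lower bounds for $\dim S(M)$ itself are studied in \cite{DKS,LB}.

\subsection*{The results}

We make no assumption on the manifolds.

\begin{theorem}\label{Thm:Main}
Let $M$ be a closed connected oriented $3$-manifold and $N\geq1$. The odd integers $r\equiv3\pmod N$ such that $RT_\xi(M,\emptyset)\neq0$ for all $\xi$ of order $2r$ form a set of positive lower density. In particular, $ev_M(\emptyset)\neq0$.
\end{theorem}

This will be deduced from the fact that no level is exceptional.

\begin{theorem}\label{Thm:Rigidity}
Let $M_1,\dots,M_k$ be closed connected oriented $3$-manifolds, let $\xi_0\in\U$ have level $r_0\geq3$, and let $\lambda_1,\dots,\lambda_k\in\C(A)$ be regular at $\xi_0$. Suppose that
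\[
F(\xi)=\sum_i\lambda_i(\xi)\,\theta_\xi(M_i)
\]
does not vanish at $\xi_0$. Then, for every $N\geq1$, the levels $r\equiv r_0\pmod N$ at which $F(\xi)\neq0$ for some $\xi$ of the same type as $\xi_0$ form a set of positive lower density.
\end{theorem}

Since $\theta_\xi$ is multiplicative under connected sum, this also covers polynomial relations.

\begin{corollary}\label{Cor:Equal}
If $\theta_\xi(M)=\theta_\xi(M')$ at all levels outside a set of lower density zero, then $\theta_\xi(M)=\theta_\xi(M')$ at every level $r\geq3$.
\end{corollary}

\begin{corollary}\label{Cor:Boundary}
For every compact oriented $3$-manifold $X$, the vector $RT_\xi(X)\in RT_\xi(\partial X)$ of the $SO_3$ theory is non-zero for a set of levels of positive lower density. The empty link is non-zero in $S(X)$.
\end{corollary}

\begin{remark}\label{Rk:Links}
Theorem \ref{Thm:Rigidity} fails if links are allowed. The $SO_3$ invariant of $(S^1\times S^2,S^1\times\{*\})$ is non-zero at level $3$ and zero at all higher levels. So the theorem is not a formal property of $q$-hypergeometric sums, and some topology has to enter. We make no claim about prime levels, and Theorem \ref{Thm:Main} concerns the type $SO_3$ only.
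\end{remark}

In Section \ref{Sec:StateSum} we write the invariant as a state sum, and attach to it a set of \emph{directions}, each with a \emph{weight}. In Section \ref{Sec:Surfaces} we identify directions with surfaces and bound the weight by half the Euler characteristic. Section \ref{Sec:Standard} gives a reciprocity formula exchanging $e^{2\pi ia/r}$ and $e^{-2\pi ir/a}$, and shows that roots of unity of large order are never exceptional. As $a$ only matters modulo $4r$, reciprocity turns a small level $r$ into an arbitrarily large level $a$, provided that its coefficients have no pole at $a/r$. In Section \ref{Sec:Poles} we locate the poles in terms of the weights. The theorems are proved in Section \ref{Sec:Concl}.

Several ingredients have earlier sources. That state integrals relate two such roots of unity is known from the work of Garoufalidis--Kashaev \cite{GK} and from the study of quantum modularity \cite{GZ,GW,Whe}. The assignment of five tetrahedra to the $R$-matrix goes back to D.~Thurston \cite{Thu}. Normal surfaces appear in quantum invariants in \cite{FKB,GHHR}, and the reading of a negative quadrilateral as an octagon is Burton's \cite{Bur}.

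\section{A state sum for $ev_M(\emptyset)$}\label{Sec:StateSum}

We write $e(x)=e^{2\pi ix}$, $x^-=\min(x,0)$ and $x^+=\max(x,0)$. A rational number is written $\sigma=a/r$ in lowest terms, with $r>0$. We put
\[
A=e(\sigma/4),\qquad q^x=e(\sigma x),\qquad \{n\}!=\prod_{j=1}^n(A^{2j}-A^{-2j}),\qquad (q)_n=\prod_{j=1}^n(1-q^j).
\]
Then $A$ has level $r$. It is of type $SU_2$ if $a$ is odd, and of type $SO_3$ if $a\equiv2\pmod4$.

\begin{definition}\label{Def:Factorial}
A \emph{factorial sum} is a function on $\Q$ of the form
\[
f(\sigma)=\sum_{x\in V\cap\{0,\dots,r-1\}^m}(-1)^{l(x)}A^{P(x)}\prod_j\{x_j\}!^{\,\epsilon_j},
\]
where $V\subset\R^m$ is a rational subspace, $\epsilon_j\in\{-1,0,1\}$, and $l$ and $P$ are a linear form and a polynomial of degree at most $2$ on the lattice $V\cap\Z^m$, both with integer coefficients. Let $P_1,P_2$ be the linear and quadratic parts of $P$.

A \emph{direction} of $f$ is a pair $(y,p)\in V\times\R^m$ such that $y_jp_j=0$ for all $j$ and
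\begin{equation}\label{eq:direction}
\half dP_2(y)-\sum_j\pi_j\,dx_j=0\ \text{ on }V,\qquad\text{where }\pi_j=2p_j+\epsilon_j|y_j|.
\end{equation}
Its \emph{weight} is
\begin{equation}\label{eq:weight}
w=-\tfrac14P_1(y)+\tfrac14\sum_j\epsilon_j|y_j|+\sum_jp_j^-=-\tfrac14P_1(y)+\tfrac14\sum_j\pi_j-\half\sum_j|p_j|.
\end{equation}
It \emph{dominates} $(y',p')$ if each $(y'_j,p'_j)$ is a non-negative multiple of $(y_j,p_j)$. We call $f$ \emph{regular} if every non-zero rational direction dominates a non-zero direction $(y',p')\in\Z^m\times\half\Z^m$ whose weight lies in $\half\Z$ and is at most $1$.
\end{definition}

\begin{lemma}\label{Lemma:Positive}
Every closed connected oriented $3$-manifold is obtained by integral surgery on the closure of a positive braid word containing every generator.
\end{lemma}

\begin{proof}
Start with a surgery link that is the closure of $\beta\in B_n$, and let $\Delta_n^2$ be the full twist. Blowing up along the braid axis replaces $\beta$ by $\beta\Delta_{n+1}^2\in B_{n+1}$. After $k$ steps we get $\beta\Delta_{n+1}^2\cdots\Delta_{n+k}^2$. This is $\beta\Delta_n^{2k}$ times a positive word containing every generator, and $\beta\Delta_n^{2k}$ is positive for large $k$.
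\end{proof}

Let $\cL$ be such a closed braid, with at least two strands. Let $f_C$ be the framing of a component $C$ relative to the blackboard framing. The crossings cut the diagram into arcs. At a crossing, call \emph{strand $1$} the one that enters on the left and \emph{strand $2$} the other. A bar denotes a value on the same strand after the crossing.

A \emph{state} assigns numbers $(i,j)$ to each arc and $k$ to each crossing, with
\[
(\bar i_1,\bar j_1)=(i_1-k,j_1+k),\qquad(\bar i_2,\bar j_2)=(i_2+k,j_2-k).
\]
The \emph{colour} $c=i+j$ is constant on each component. Put $\mu=j-i$, and let $\mu_{\rm tot}$ be the sum of the $\mu$ over a horizontal section of the braid. As coordinates on states we take the colours, with $\epsilon=0$, and at each crossing
\[
(x_1,\dots,x_5)=(i_1,j_2,\bar i_1,\bar j_2,k),\qquad(\epsilon_1,\dots,\epsilon_5)=(1,1,-1,-1,-1).
\]
Each component occurs both as a strand $1$ and as a strand $2$, so every $i$ and every $j$ is a sum of coordinates. Hence the real states form a subspace $V\subset\R^m$, and $V\cap\{0,\dots,r-1\}^m$ is the set of states in non-negative integers with colours less than $r$.

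\begin{lemma}\label{Lemma:StateSum}
For $A\in\U$ of level $r\geq3$, the number $(A^2-A^{-2})^{\#\cL}\langle\cL(\omega)\rangle$ is, up to a factor depending only on the type, a signed sum of the factorial sums on $V$ given by
\begin{equation}\label{eq:P}
P=\sum_{\rm crossings}(\bar\mu_1\bar\mu_2+k^2-k)+2\mu_{\rm tot}+\sum_C\bigl(f_C(c_C^2+2c_C)\pm2(c_C+1)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $e_c$ be the Chebyshev colours, so that $\langle e_c\rangle=(-1)^c[c+1]$, where $[n]=\frac{A^{2n}-A^{-2n}}{A^2-A^{-2}}$. The colour $\sum_{c=0}^{r-1}\langle e_c\rangle e_c$ equals $\omega$ in type $SU_2$. It is equivalent to $2\omega$ in type $SO_3$, where $e_{r-2-c}$ is equivalent to $e_c$ \cite{BHMV}.

Up to a sign $(-1)^l$ with $l$ linear in the colours, the coloured bracket is the quantum $\mathfrak{sl}_2$ invariant \cite{KM,GL}. The module of colour $c$ has a basis $v_{i,j}$ with $i+j=c$, on which
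\[
Hv_{i,j}=\mu v_{i,j},\qquad Ev_{i,j}=[i]v_{i-1,j+1},\qquad Fv_{i,j}=[j]v_{i+1,j-1}.
\]
The $R$-matrix $A^{H\otimes H}\sum_kA^{k(k-1)}(A^2-A^{-2})^kE^k\otimes F^k/[k]!$ therefore has entries
\[
A^{\bar\mu_1\bar\mu_2+k^2-k}\,\frac{\{i_1\}!\,\{j_2\}!}{\{\bar i_1\}!\,\{\bar j_2\}!\,\{k\}!}.
\]
The quantum trace contributes $A^{2\mu_{\rm tot}}$, and each change of framing contributes $(-1)^cA^{c^2+2c}$. It remains to expand each factor $[c+1]$.
\end{proof}

\section{Directions and normal surfaces}\label{Sec:Surfaces}

This section proves the following statement.

\begin{proposition}\label{Prop:Regular}
The factorial sums \eqref{eq:P} are regular.
\end{proposition}

Let $(y,p)$ be a direction. We keep the letters $i,j,k,c,\mu$ for the state $y$. We write $p_1,\dots,p_5$ for the entries of $p$ at a crossing, and $p_C$ for its entry at the colour of $C$.

\begin{lemma}\label{Lemma:Weight}
Put $\mathfrak s=\sum_{\rm crossings}\bigl(|p_1|+\dots+|p_4|+|k^-|+2|p_5^-|\bigr)$. Then
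\[
2w=-\mu_{\rm tot}+\sum_C(\mp c_C-2p_C^+)-\mathfrak s.
\]
\end{lemma}

\begin{proof}
Evaluate \eqref{eq:direction} on the state with $i=j=1$ and $k=0$ everywhere. This gives
\[
\sum_j\pi_j=2\sum_Cf_Cc_C+\sum_{\rm crossings}(2p_5-|k|)-2\sum_Cp_C.
\]
Substitute this and $P_1=-\sum k+2\mu_{\rm tot}+\sum_C(2f_Cc_C\pm2c_C)$ in \eqref{eq:weight}.
\end{proof}

\subsection*{The equations of a direction}

Split one arc of each component at a marked point. The form \eqref{eq:direction} is a sum of local terms, namely $(f_Cc-2p_C)(di+dj)$ at a marked point and $\half d(\bar\mu_1\bar\mu_2+k^2)-\sum_{j=1}^5\pi_jdx_j$ at a crossing. By the method of Lagrange multipliers, it vanishes on $V$ if and only if there are numbers $X,Y$ on each arc such that every local term equals
\[
\sum_{\rm incoming}(X\,di+Y\,dj)-\sum_{\rm outgoing}(X\,di+Y\,dj).
\]
At a crossing, the coefficients of $dj_1,di_2,di_1,dj_2,dk$ give
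\begin{gather*}
Y_1-\bar Y_1=\half\bar\mu_2,\qquad X_2-\bar X_2=-\half\bar\mu_1,\\
X_1-\bar X_1=-\half\bar\mu_2-\pi_1-\pi_3,\qquad Y_2-\bar Y_2=\half\bar\mu_1-\pi_2-\pi_4,\\
\bar X_1-\bar Y_1-\bar X_2+\bar Y_2=\bar\mu_2-\bar\mu_1+k+\pi_3+\pi_4-\pi_5.
\end{gather*}
Choose numbers $b$ on the regions of the diagram such that $\mu=b_{\rm left}-b_{\rm right}$ on each arc, and put $u=\half b_{\rm right}-X$ and $u'=\half b_{\rm left}-Y$. Around a crossing, let $b_0$ and $b_2$ be the left and right values, and let $b_1$ and $\bar b_1$ be the values between the strands before and after it. Then
\begin{equation}\label{eq:b}
b_1+\bar b_1=b_0+b_2+2k.
\end{equation}
The five equations become
\begin{equation}\label{eq:kept}
\bar u'_1=u'_1,\qquad\bar u_2=u_2,
\end{equation}
together with the existence of numbers $L_1,L_2$ such that
\begin{equation}\label{eq:L}
\begin{aligned}
&L_1=u_1'-u_1+\half(b_0+b_1)+\pi_1=u_1'-\bar u_1+\half(\bar b_1+b_2)-\pi_3,\\
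&L_2=u_2-u_2'+\half(b_1+b_2)+\pi_2=u_2-\bar u_2'+\half(b_0+\bar b_1)-\pi_4,\\
&L_1+L_2=b_0+b_2+k-\pi_5.
\end{aligned}
\end{equation}
At the marked point of $C$, both $u$ and $u'$ increase by $f_Cc-2p_C$.

\subsection*{A layered triangulation}

Take a disc with two boundary vertices, the \emph{poles}, and a row of punctures, one for each strand. Cut it into once-punctured bigons by edges joining the poles. Join each puncture to the two poles by a \emph{north edge} and a \emph{south edge}. These cut its bigon into a left and a right triangle.

For each crossing we perform five flips, numbered like the coordinates.
\begin{itemize}
\item Flip $1$ replaces the north edge of puncture $1$ by a loop at the south pole, and flip $2$ replaces the south edge of puncture $2$ by a loop at the north pole. Each of these punctures now lies in a self-folded triangle.
\item Flip $5$ is then performed on the edge between the two bigons. The sides of its quadrilateral are the two loops and the two outer sides of the bigons.
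\item Flips $3$ and $4$ replace the loops by a new north edge for puncture $1$ and a new south edge for puncture $2$.
\end{itemize}
We recover the initial triangulation with the two punctures exchanged. Attach one tetrahedron for each flip, and glue the last disc to the first. In the resulting complex $\mathcal T$, every edge except the two boundary edges of the disc is created by one flip and removed by one flip.

Each component $C$ gives a vertex of $\mathcal T$ whose link is a torus $T_C$. A basis of $H_1(T_C)$ is formed by the \emph{meridian}, which is the link of the puncture in a disc, and the \emph{longitude}, which passes through the left triangles and the self-folded ones.

We now label the edges of each tetrahedron. The edges joining the two poles correspond to the regions and get the labels $b$. The loops get $L_1$ and $L_2$. In tetrahedra $1$ and $3$, the north edge gets $u$; the south edge appears twice, and gets $u'+c/2$ on the left and $u'-c/2$ on the right. In tetrahedra $2$ and $4$, the south edge gets $u'$, and the north edge gets $u-c/2$ on the left and $u+c/2$ on the right. Here $u,u'$ are read on the adjacent arc. Across every face the labels agree, up to adding a common constant to the edges at the puncture.

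Consider the three sums of labels of opposite edges in a tetrahedron, the first being that of the two diagonals of the flip. Equations \eqref{eq:b} and \eqref{eq:L} say that, up to a common additive constant, these sums are
\begin{equation}\label{eq:table}
\begin{array}{ll}
(|y_j|+2p_j,\ y_j,\ -y_j)&\text{in tetrahedra }j=1,2,\\
(|y_j|-2p_j,\ y_j,\ -y_j)&\text{in tetrahedra }j=3,4,\\
(2k,\ 0,\ 2k^+-2p_5)&\text{in tetrahedron }5.
\end{array}
\end{equation}
As $y_jp_j=0$, two of the sums are equal and the third differs from them by $2(|y_j|+|p_j|)$. For a normal quadrilateral the sums of intersection numbers are $(0,2,2)$ in some order, and for a normal octagon they are $(4,2,2)$. So the four half-axes on which $(y_j,p_j)$ may lie correspond to the three types of quadrilateral and to one type of octagon.

\begin{proof}[Proof of Proposition \ref{Prop:Regular}]
Let $(y,p)$ be a non-zero rational direction.

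\emph{Step 1: a surface.} After scaling, we may assume that all the labels are multiples of $4$. We may also add large constants at the vertices: add $2B$ to each $b$ and $L$, and $B+B'$ to each $u$ and $u'$. Put $|y_j|+|p_j|$ parallel quadrilaterals or octagons in each tetrahedron, as prescribed by \eqref{eq:table}. Once their intersection numbers are subtracted from the labels, the three sums are equal. The remaining labels are therefore realised by normal triangles, with positive integer multiplicities. Finally, add infinitely many triangles at each puncture corner.

The arcs match across all faces. The points of each edge, numbered from a pole, match around that edge. So we obtain a surface $S$.

Near the vertex of $C$, the surface consists of triangles. Following a loop of $T_C$ shifts their order by an integer, which defines a class $\nu_C\in H^1(T_C,\Z)$. Up to sign, the labels show that
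\begin{equation}\label{eq:nu}
\nu_C(\text{meridian})=c_C,\qquad\nu_C(\text{longitude})=f_Cc_C-2p_C.
\end{equation}
Indeed, the shifts by $\pm c/2$ met along the longitude cancel, leaving the jump at the marked point. If $\nu_C=0$, the triangles close to the vertex form vertex-linking tori. Otherwise they form half-infinite annuli, whose number is the divisibility of $\nu_C$, as for spun-normal surfaces \cite{Til}.

The surface $S$ contains a quadrilateral or an octagon. Otherwise $y$ and $p$ would vanish at all crossings, so that $y=0$, and then $p=0$ by \eqref{eq:direction}. Let $S'$ be a connected component of $S$ containing such a disc.

\emph{Step 2: $S'$ defines a direction.} Its triangles near the vertex of $C$ form a subset of those of $S$ which is invariant under the shifts. Hence its class $\nu'_C$ is a non-negative multiple of $\nu_C$. If $S'$ has no end at $C$, we set $\nu_C'=0$ and add vertex-linking tori for this step.

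We reverse the construction. Let the $b$ and the $L$ be the intersection numbers of $S'$ with the edges. Number the points of $S'$ on the north and south edges from the poles. In a left triangle, a normal arc close to the puncture has south number minus north number equal to a constant $d_{\rm left}$. Define $d_{\rm right}$ in the same way. Put $c=d_{\rm left}-d_{\rm right}$ and $u'-u=\half(d_{\rm left}+d_{\rm right})$. The self-folded triangles show that $c$ is constant along $C$. Choose $u$ after the marked point, propagate it by \eqref{eq:kept}, and define $p_C$ from the jump at the marked point. Define $i,j,k$ from $c$, $\mu=b_{\rm left}-b_{\rm right}$ and \eqref{eq:b}.

In each tetrahedron, the labels at the puncture are now the numbers of the corners of a triangle close to it, up to a common constant. So the three sums are those given by the quadrilaterals or octagons of $S'$. Thus \eqref{eq:table} holds with integers $(y'_j,p'_j)$ on the same closed half-axis as $(y_j,p_j)$, and this gives \eqref{eq:L}. By \eqref{eq:nu}, the new pair $(c_C,p_C)$ lies in $\Z\times\half\Z$ and is a non-negative multiple of the old one.

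We have obtained a non-zero direction $(y',p')\in\Z^m\times\half\Z^m$ dominated by $(y,p)$. From now on all the notation refers to it. Its weight is in $\half\Z$ by Lemma \ref{Lemma:Weight}.

\emph{Step 3: the Euler characteristic.} We use the combinatorial Gauss--Bonnet formula, as in \cite{LT}. Give a corner of a disc the angle $\pi$ if it lies on a diagonal of the flip, and $0$ otherwise. The curvature of a disc, in units of $2\pi$, is then $1$ minus half its number of corners of angle $0$. It equals
\begin{itemize}
\item $0$ for a triangle, and for a quadrilateral meeting the diagonals;
\item $-1$ for the third quadrilateral, and for the octagon meeting each diagonal twice;
\item $-2$ for the other octagons.
\end{itemize}
By \eqref{eq:table}, the discs contribute $-\mathfrak s$ in total. A vertex of $S'$ has total angle $2\pi$, unless it lies on a boundary edge of the disc, in which case its total angle is $0$. Let $b_L,b_R\geq0$ be the numbers of points of $S'$ on these two edges.

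The ends contribute nothing. Indeed, the angles on $T_C$ have zero curvature, so the total turning of an essential simple curve is a linear function of its homology class. It vanishes on the meridian, which has angle $\pi$ on each side at both its vertices. It also vanishes on the longitude, which only cuts off corners of angle $0$. Therefore
\[
\chi(S')=b_L+b_R-\mathfrak s.
\]
If $c_C\neq0$, then $p_C=0$, and $S'$ has exactly $|c_C|$ ends at $C$ by \eqref{eq:nu}. Since $\mu_{\rm tot}=b_L-b_R$, Lemma \ref{Lemma:Weight} gives
\[
2w\leq b_L+b_R-\mathfrak s+\sum_C|c_C|\leq\chi(S')+\#\{\text{ends of }S'\}.
\]
The right-hand side is the Euler characteristic of a closed connected surface. Hence $w\leq1$.
\end{proof}

\section{Reciprocity for standard sums}\label{Sec:Standard}

We now turn to sums over a cube. Let $\kappa=(Q,\varepsilon,\alpha,\beta)$, where $Q$ is a symmetric integer $m\times m$ matrix, $\varepsilon\in\{0,1\}^m$ and $\alpha,\beta\in\C^m$. For a Laurent polynomial $R$ in $z=(z_1,\dots,z_m)$, put
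\[
Z_\kappa(R;\sigma)=\sum_{n\in\{0,\dots,r-1\}^m}F_\kappa(n)R(q^n),\qquad
F_\kappa(n)=e(\beta\cdot n)\,q^{\frac12n^TQn+\alpha\cdot n}\prod_j(q)_{n_j}^{\varepsilon_j}.
\]
Let $Y_j$ be the substitution $z_j\mapsto qz_j$, let $\mathbf e_j$ be the $j$th basis vector, and define commuting operators
\[
X_j=e(\beta_j)q^{\alpha_j+Q_{jj}/2}z^{Q\mathbf e_j}Y_j.
\]
The operators $\Theta_j=(1-qz_j)^{\varepsilon_j}X_j$ satisfy
\begin{equation}\label{eq:Theta}
F_\kappa(n)\,(\Theta_jR)(q^n)=F_\kappa(n+\mathbf e_j)\,R(q^{n+\mathbf e_j}).
\end{equation}

\begin{definition}
A \emph{standard function} is a function $\sigma\mapsto r^k\phi(a,r)Z_\kappa(z^l;\sigma)$, where $k\in\Z$, $l\in\Z^m$, $\alpha$ and $\beta$ are rational, and $\phi$ is periodic in both variables.
\end{definition}

A product of standard functions is standard.

\subsection{Finiteness}

The next lemma is a form of the finiteness of $q$-holonomic systems \cite{Sab,WZ}. We prove it by the usual count of dimensions.

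\begin{lemma}\label{Lemma:Finite}
Let $\alpha,\beta\in\frac1s\Z^m$ with $s$ even, and put $u=q^{1/s}$. There are finitely many monomials $z^l$ with the following property. For every $R$, there are polynomials $\Pi\neq0$ and $\Pi_l$ such that $\Pi(u)Z_\kappa(R;\sigma)=\sum_l\Pi_l(u)Z_\kappa(z^l;\sigma)$ for all $\sigma\in\Q$.
\end{lemma}

\begin{proof}
Put $E_j=(1-\Theta_j)(1-z_j)$. By \eqref{eq:Theta}, the sum $Z_\kappa(E_jR;\sigma)$ telescopes, and it is zero because $1-q^{n_j}$ vanishes for $n_j=0$ and $n_j=r$. It suffices to bound the dimension of $\mathcal P/\sum_jE_j\mathcal P$, where $\mathcal P=\C(u)[z^{\pm1}]$.

Take independent linear forms $\varphi_1,\dots,\varphi_D$ on this quotient. For some $d\geq1$, they are independent on the monomials with exponents in $[-d,d]^m$. Consider the $Dd^m$ forms $O\mapsto\varphi_i(Oz^l)$, with $l\in[0,d)^m$, on the span of the operators $z^gY^h$ with $g\in[-2d,2d]^m$ and $h\in[0,d)^m$. They are independent, since an interpolation polynomial in $Y$ fixes any one of these $z^l$ and kills the others.

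That span is contained in the span of the $z^gX^h$ with $g\in[-d',d']^m$ and $h\in[0,d']^m$, where $d'=C_0d$ and $C_0$ depends only on $Q$. The latter space is a tensor product over $j$ of spaces of polynomials in $z_j^{\pm1},X_j$. The operator $E_j$ has degree at most $2$ in $z_j$ and $1$ in $X_j$, and multiplication by it is injective. So the elements $E_jO$ in the $j$th space have codimension at most $4d'+1$. Our forms factor through the tensor product of the quotients. Hence $Dd^m\leq(4d'+1)^m$, and $D\leq(5C_0)^m$.
\end{proof}

\subsection{The reciprocity formula}

Let $\sigma>1$ be real, $\tau=1/\sigma$ and $\gamma=(\tau-1)/2$. Define $\Psi$ by $\Psi(0)=1$ and
\begin{equation}\label{eq:Psi}
\Psi(\gamma+it)={\rm const}\cdot\exp\Bigl(-\int_{\R+i0}\frac{e^{2itv}}{4\sinh(v)\sinh(\tau v)}\,\frac{dv}v\Bigr).
\end{equation}
This is the inverse of Faddeev's quantum dilogarithm in rescaled variables. We use the following classical properties \cite{Fad}, \cite[Appendix A]{AK}. The function $\Psi$ is meromorphic, with poles at the points $-1-n-k\tau$ for integers $n,k\geq0$, and
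\[
\Psi(x)=(1-e(\sigma x))\Psi(x-1),\qquad\Psi(x+\tau)=(1-e(x))\Psi(x).
\]
Moreover $\Psi(\gamma+it)\Psi(\gamma-it)={\rm const}\cdot e^{-i\pi\sigma t^2}$, and $\Psi(\gamma+it)$ tends to a non-zero constant as $\Re t\to+\infty$ in any horizontal strip.

Put $\kappa^*=(Q,\varepsilon,-\beta,\alpha)$, $\mathbf1=(1,\dots,1)$ and
\begin{equation}\label{eq:lambda}
\lambda=-\sigma\alpha-\beta+\half(\sigma-1)Q\mathbf1.
\end{equation}
We fix $\beta$, and regard $\alpha$, or equivalently $\lambda$, as a complex variable.

\begin{proposition}\label{Prop:Reciprocity}
There is an integer $C_Q$, depending only on $Q$, such that the following holds for every integer $K>C_Q$. If $\sigma>1$ and $|\Re\lambda_j|<K-C_Q$ for all $j$, there is a Laurent polynomial $R$, with exponents at most $K+C_Q$ in absolute value and coefficients continuous in $(\sigma,\alpha)$, such that
\begin{equation}\label{eq:reciprocity}
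Z_\kappa(1;\sigma)=Z_{\kappa^*}(R;-1/\sigma)\qquad\text{for rational }\sigma.
\end{equation}
For $\sigma>3$, each coefficient of $R$ is a finite linear combination of integrals
\begin{equation}\label{eq:I}
I(\lambda)=\int_{\R^m}e^{-i\pi\sigma t^TQt+2\pi\lambda\cdot t}\prod_jg_j(t_j)\,dt,\qquad g_j(t)=\Psi(\gamma+it)^{\varepsilon_j}\rho_j\bigl(e(\gamma+it)\bigr),
\end{equation}
with coefficients continuous in $\sigma$ and entire in $\alpha$. The $\rho_j$ are rational functions, independent of $\alpha$ and continuous in $\sigma$. They have poles only at $1$ and $e(-\tau)$, and vanish to order at least $K-C_Q$ at $0$ and $\infty$.
\end{proposition}

\begin{proof}
The function
\[
G(x)=e\bigl(\sigma(\half x^TQx+\alpha\cdot x)+\beta\cdot x\bigr)\prod_j\Psi(x_j)^{\varepsilon_j}
\]
is holomorphic for $\Re x_j>-1$, and $G(n)=F_\kappa(n)$. On $x=\gamma\mathbf1+it$, its first factor is a constant times the Gaussian in \eqref{eq:I}. Define
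\[
T_jf(x)=f(x+\mathbf e_j),\qquad D_jf(x)=\frac{G(x)}{G(x-\tau\mathbf e_j)}f(x-\tau\mathbf e_j).
\]
With $z=e(x)$, the multiplier of $D_j$ is the Laurent polynomial
\[
e\bigl(\alpha_j+\tau\beta_j-\half\tau Q_{jj}\bigr)\,z^{Q\mathbf e_j}\,(1-e(-\tau)z_j)^{\varepsilon_j}.
\]
So all these operators commute, and $D_jG=G$. On Laurent polynomials in $z$, the operator $D_j$ is the operator $\Theta_j$ of $\kappa^*$ at the point $-\tau$.

\emph{Construction of $R$.} Let
\[
H(x,w)=-\Bigl(\frac{\sin\pi x}{\sin\pi w}\Bigr)^{2K}\frac1{1-e(x-w)},\qquad hf(x)=\int_{\gamma+i\R}H(x,w)f(w)\,dw\quad(\gamma<\Re x<\gamma+1).
\]
Suppose that $f$ is holomorphic and $O(e^{2\pi K'|\Im w|})$, with $K'<K$, on a strip $c_1<\Re w<c_2$ containing the contour. By moving the contour slightly and taking the residue at $w=x$, we see that $hf$ extends to $c_1<\Re x<c_2+1$ and that $hf(x)-hf(x+1)=f(x)$. It is $O(e^{2\pi K|\Im x|})$, and $hf(0)=0$. Write $h_j$ for $h$ acting on $x_j$.

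Let $\vartheta_1,\dots,\vartheta_m$ be anticommuting variables and $d=\sum_j(1-D_j)\vartheta_j$, so that $d^2=0$. Let $\omega_0$ be the restriction of $G$ to the strips $\gamma-\tau-\delta<\Re x_j<\gamma+\delta$, with $0<\delta<\tau$ small. Put
\[
\eta_i=h_i\omega_{i-1},\qquad\omega_i=d\eta_i\qquad(1\leq i\leq m).
\]
The strips have width $O(\tau)$. Hence the exponential growth rate of $\omega_0$ in $x_j$ exceeds $2\pi|\Re\lambda_j|$ by at most a constant depending only on $Q$. The multipliers of the $D_j$ add another such constant. So all the integrals converge if $C_Q$ is large.

We have $(1-T_i)\omega_i=d\omega_{i-1}=0$. By induction, $\omega_i$ is periodic and entire in $x_1,\dots,x_i$. Moreover, for $j\leq i$, the components of $\eta_i$ and $\omega_i$ that do not contain $\vartheta_j$ vanish on $x_j=0$. The growth bounds show that $\omega_m=\pm R(e(x))\vartheta_1\cdots\vartheta_m$ for a Laurent polynomial $R$ of the stated degree. The sign is fixed below.

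\emph{Proof of \eqref{eq:reciprocity}.} Let $\tau=r/a$. Starting at $0$, move by $+1$ (a $T$-step) from points less than $\gamma$, and by $-\tau$ (a $D$-step) from the others. This is a rotation of the interval $[\gamma-\tau,\gamma+1)$. It returns to $0$ after $r$ steps $T$ and $a$ steps $D$.

In the variable $x_j$, attach to each step the product of the operators $T_j,D_j$ of all previous steps. Let $\mathcal A_j$ be the sum of these products over the $D$-steps, and $\mathcal B_j$ their sum over the $T$-steps. Near $x_j=0$, the operator $\mathcal B_j$ only uses values near $[\gamma-\tau,\gamma]$, and $\mathcal A_j$ only values near $[\gamma,\gamma+1]$. By telescoping,
\begin{equation}\label{eq:staircase}
\mathcal A_j(1-D_j)+\mathcal B_j(1-T_j)=1-T_j^rD_j^a.
\end{equation}
Since $r=a\tau$, the right-hand side is multiplication by a function.

Let $[i]=\{1,\dots,i\}$, index the components of a form by subsets, and put
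\[
\Sigma_i=(\mathcal A_1\cdots\mathcal A_i\mathcal B_{i+1}\cdots\mathcal B_m\,\omega_{i,[i]})(0).
\]
We have $\omega_{i,[i]}=\sum_{j\leq i}\pm(1-D_j)\eta_{i,[i]\setminus j}$, and $\eta_{i,[i]\setminus j}$ vanishes on $x_j=0$. By \eqref{eq:staircase}, we may replace $\mathcal A_j(1-D_j)$ by $-\mathcal B_j(1-T_j)$ in the $j$th term. The terms with $j<i$ then vanish by periodicity, and the last one gives $\Sigma_i=\pm\Sigma_{i-1}$, with a sign depending only on $i$.

Now $\mathcal B_j$ acts on $G$ as $\sum_{n<r}T_j^n$, so that $\Sigma_0=Z_\kappa(1;\sigma)$. Likewise $\mathcal A_j$ acts on periodic functions as $\sum_{k<a}D_j^k$, so that $\Sigma_m=\pm Z_{\kappa^*}(R;-\tau)$ by \eqref{eq:Theta}. This proves \eqref{eq:reciprocity} for the right choice of sign.

\emph{The coefficients.} The function $R(e(x))$ is a sum of terms in which each $h_j$ occurs once and each $D_j$ at most once. Let $\tau<1/3$ and let $x$ be close to $0$. If $D_j$ is applied after $h_j$, it changes the kernel to $H(x_j-\tau,w_j)$. If it is applied before, we translate the contour by $\tau$, which crosses no pole, and the kernel becomes $H(x_j,w_j+\tau)$. The multipliers only add monomials with exponents bounded in terms of $Q$. Finally, the coefficients of $R$ are fixed linear combinations of finitely many derivatives of $R(e(x))$ at $x=0$. This gives the form \eqref{eq:I}.
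\end{proof}

\subsection{Roots of unity of large order}

Fix a sequence $B_n\to\infty$. Call a subset of $\Q$ \emph{negligible} if, for every $c>0$, it has $o(B_n^2)$ elements $a/r$ with $|a|,r\leq cB_n$. This property is preserved by finite unions and by the action of $GL_2(\Z)$.

\begin{proposition}\label{Prop:Large}
Let $t_1,\dots,t_D$ be standard functions. There is an integer $r_1$ with the following property. Let $x_0\in\Q$ have denominator greater than $r_1$, and let $G_1,\dots,G_D$ be continuous near $x_0$. If $\sum_iG_it_i$ vanishes near $x_0$ outside a negligible set, then it vanishes at $x_0$.
\end{proposition}

\begin{proof}
Replacing $\sigma$ by $\sigma+1$ changes $\beta$ to $\beta+\alpha+\half(Q_{jj})_j$. Replacing $\sigma$ by $-\sigma$ changes $(Q,\alpha,\beta)$ to $(-Q-\operatorname{diag}\varepsilon,-\alpha-\varepsilon/2,\beta+\varepsilon/2)$. So the $t_i$ belong to a family of standard functions that is stable under these two operations and under $\kappa\mapsto\kappa^*$, and that involves finitely many $(k,Q,\varepsilon)$ and a single even denominator and period $s$. By Lemma \ref{Lemma:Finite}, finitely many members generate the family over $\C(q^{1/s})$. It suffices to treat the vector $t$ of these generators, with $x_0\in(0,1)$.

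Let $g_1(x)=1/(1+x)$ and $g_2(x)=1-g_1(x)$. Apply Proposition \ref{Prop:Reciprocity} at $\sigma=1+x\in(1,2)$, where one value of $K$ suffices. The factor $r^k$ becomes $\sigma^{-k}a^k$. After reducing to the generators, we get
\begin{equation}\label{eq:transport}
t(x)=W_j(x)\,t(g_jx)\qquad(j=1,2).
\end{equation}
The matrices $W_j$ are continuous on $(0,1)$ outside a finite set, and \eqref{eq:transport} holds outside this set. Choose $r_1$ greater than the denominators of its rational points.

The maps $g_j$ increase denominators, and they make $\Q\cap(0,1)$ into a binary tree with root $1/2$. For a word $g$ in $g_1,g_2$, the denominator of $gx_0$ is at most the product of those of $x_0$ and $g(1/2)$. So $x_0$ has at least $cB^2$ descendants of denominator at most $B$, for some $c>0$ and all large $B$. Every open subinterval of $(0,1)$ contains some $g[0,1]$. Hence the descendants of $x_0$ in such an interval do not form a negligible set.

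For $x\in(0,1)$, let $E(x)$ be the space of values at $x$ of the continuous row vectors that are defined near $x$ and kill $t$ outside a negligible set. Take a point at which $\dim E$ is maximal, and finitely many such row vectors giving a basis there. They give a basis of $E(x)$ on a whole interval. On that interval, $E(x)$ therefore kills $t(x)$ outside a negligible set. In particular, $E(gx_0)$ kills $t(gx_0)$ for some word $g$.

Iterating \eqref{eq:transport} gives $t(x)=W(x)t(gx)$ near $x_0$, with $W$ continuous. If a continuous row vector $G$ kills $t$ near $x_0$ outside a negligible set, then $G(x_0)W(x_0)\in E(gx_0)$. Hence $G(x_0)t(x_0)=0$.
\end{proof}

\section{The poles of the reciprocity formula}\label{Sec:Poles}

For fixed $\alpha$, the vector $\lambda$ grows with $\sigma$. Proposition \ref{Prop:Reciprocity} then requires $K$ to grow as well, and with it the bound $r_1$ of Proposition \ref{Prop:Large}. To avoid this, we keep $K$ fixed and continue the integrals \eqref{eq:I} analytically in $\lambda$.

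\subsection{Continuation of the integrals}

All estimates below are locally uniform in $\sigma>3$. For one of the functions $g=g_j$ in \eqref{eq:I}, with $\varepsilon=\varepsilon_j$, consider the Gaussian wave packet transform
\[
\Phi[g](y,\zeta)=\int_\R g(t)\,e^{-\pi(t-y)^2-2\pi i\sigma\zeta(t-y/2)}\,dt.
\]
For $\mathbf u=(u_1,u_2)$, put $\nabla_{\mathbf u}=u_1\partial_y+u_2\partial_\zeta+i\pi\sigma(u_1\zeta-u_2y)$. An integration by parts gives
\begin{equation}\label{eq:nabla}
\nabla_{\mathbf u}\Phi[g]=\Phi[(u_1\partial_t-2\pi i\sigma u_2t)g].
\end{equation}
The \emph{rays} of $g$ are the half-lines spanned by $(1,0)$, $(-1,\varepsilon)$ and $(0,\pm1)$. The \emph{exponents} of the first two are the numbers $n\sigma+k$, for integers $n\geq0$ and $k\geq K-C_Q$. The exponents of the last two are the numbers $(n+\half)\sigma+k+\half$, for integers $n\geq0$ and $k\geq-2$.

Given $N>0$, call a smooth function on a subset of $\R^2$ \emph{small} if it and each of its derivatives are bounded by a polynomial times $e^{-N|(y,\zeta)|}$.

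\begin{lemma}\label{Lemma:Rays}
Let $N>0$.
\begin{enumerate}
\item The function $\Phi[g]$ is small outside any conic neighbourhood of the rays.
\item For each of the four vectors $\mathbf u$ above, there is a finite product $P_{\mathbf u}(X)=\prod_\nu(X+2\pi\nu)$ over exponents of its ray, possibly repeated, such that $P_{\mathbf u}(\nabla_{\mathbf u})\Phi[g]$ is small on a conic neighbourhood of that ray. The neighbourhood does not depend on $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:nabla}, derivatives only replace $g$ by functions $t^a\partial_t^bg$, for which the proof is the same.

Suppose first that $|y|\geq c|\zeta|$ for some $c>0$, and that $|y|$ is large. The range $|t-y|\geq|y|/2$ contributes $O(e^{-\pi y^2/4})$. Over the remaining range $g$ has no poles. In any horizontal strip it is a bounded function, times $e^{-i\pi\sigma\varepsilon t^2}$ if $y<0$. Moving this part of the contour by $\pm iM$ gives the bound $O(e^{-2\pi\sigma M|\zeta+\varepsilon y^-|})$, up to terms of Gaussian decay. Since $M$ is arbitrary, (1) follows.

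For $\mathbf u=(1,0)$, move the contour in \eqref{eq:Psi} upwards. As $t\to+\infty$, and up to an error of any prescribed exponential order, $\log\Psi(\gamma+it)$ is a constant plus a sum of residues. This sum solves a differential equation with constant coefficients whose characteristic roots are of the form $-2\pi k$ and $-2\pi n\sigma$, with $k,n\geq1$. Products of such solutions solve an equation whose roots are the sums of the roots. Expanding the exponential and $\rho_j$, we find $P_{\mathbf u}$ such that $P_{\mathbf u}(\partial_t)g$ decays at any prescribed exponential rate. This gives (2) for this ray. The case $\mathbf u=(-1,\varepsilon)$ follows from the formula for $\Psi(\gamma+it)\Psi(\gamma-it)$.

For $\mathbf u=(0,\pm1)$, the operator in \eqref{eq:nabla} is multiplication by $\mp2\pi i\sigma t$. The poles of $g$ occur where $\gamma+it$ is in $\Z$, in $\Z-\tau$, or is a pole of $\Psi$. So those with $\pm\Im t<0$ are at points $t=\mp i\nu/\sigma$, with $\nu$ an exponent. Choose $P_{\mathbf u}$ to cancel the poles with $|\Im t|\leq M$ on that side, and move the whole contour to $\Im t=\mp M$. We obtain a polynomial times $e^{-2\pi\sigma M(|\zeta|-|y|)}$, which suffices for $|y|\leq|\zeta|/2$.
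\end{proof}

For $v\in\R^m$, put $\mathbf p_j=(Qv)_j+\varepsilon_jv_j^-$. The point $(v_j,(Qv)_j)$ lies on a ray of $g_j$ exactly when $v_j\mathbf p_j=0$. A \emph{pattern} is a subset $J\subset\{1,\dots,m\}$ together with a choice of ray for each $j\in J$. Its \emph{cone} is the set of $v$ such that $(v_j,(Qv)_j)$ lies on the chosen ray for $j\in J$ and is zero for $j\notin J$. These cones are rational and polyhedral, and do not depend on $\sigma$.

\begin{proposition}\label{Prop:Poles}
Let $\mathcal V$ be a finite set obtained by choosing a non-zero vector in every non-zero cone. Let $\sigma_0>3$ and $\Lambda>0$. There is a finite product $\Delta(\sigma,\alpha)$ such that, for $\sigma$ near $\sigma_0$, the function $\Delta I$ extends holomorphically to $|\Re\lambda|<\Lambda$, and the extension is continuous in $(\sigma,\lambda)$. The factors of $\Delta$ have the form
\begin{equation}\label{eq:factor}
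(W(v)-n)\,\sigma-k,\qquad v\in\mathcal V,
\end{equation}
where
\begin{gather*}
W(v)=-\alpha\cdot v-\half\sum_j\varepsilon_jv_j^-+\sum_j\mathbf p_j^-,\qquad n=\sum_j(|v_j|+|\mathbf p_j|)\,n_j,\\
k=\beta\cdot v-\half\sum_j\varepsilon_jv_j^-+\sum_j\mathbf p_j^++\sum_j(|v_j|+|\mathbf p_j|)\,k_j.
\end{gather*}
Here $n_j\geq0$ and $k_j\geq-2$ are integers, and $k_j\geq K-C_Q$ whenever $v_j\neq0$.
\end{proposition}

\begin{proof}
Substituting $y=t-w$ gives
\[
\int_{\R^m}e^{2\pi\lambda\cdot y}\prod_j\Phi[g_j]\bigl(y_j,(Qy)_j\bigr)\,dy=I(\lambda)\int_{\R^m}e^{-2\pi\lambda\cdot w-\pi|w|^2+i\pi\sigma w^TQw}\,dw.
\]
The last integral is entire in $\lambda$ and never zero. So we may study the Laplace transform on the left.

For each ray, take a smooth cut-off function $\chi_{\mathbf u}$ supported in a thin cone around it. We take it homogeneous of degree $0$ and equal to $1$ near the ray, outside a compact set. By Lemma \ref{Lemma:Rays}, both $\Phi[g_j]-\sum_{\mathbf u}\chi_{\mathbf u}\Phi[g_j]$ and $P_{\mathbf u}(\nabla_{\mathbf u})(\chi_{\mathbf u}\Phi[g_j])$ are small.

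It therefore suffices to treat, for each pattern $(J,(\mathbf u_j))$, the products $\prod_jF_j(y_j,(Qy)_j)$ in which $F_j=\nabla_{\mathbf u_j}^{l_j}(\chi_{\mathbf u_j}\Phi[g_j])$ for $j\in J$, and $F_j$ is small for $j\notin J$. Up to polynomial factors, each $F_j$ decays exponentially in $y_j$. So their transforms converge for small $\Re\lambda$. We argue by induction on $|J|$.

Suppose that the cone of the pattern is zero. If the cut-offs are thin enough, compactness gives $c>0$, independent of $N$, such that $\sum_{j\notin J}|(y_j,(Qy)_j)|\geq c|y|$ on the support of the product. For large $N$, the transform then converges on $|\Re\lambda|<\Lambda$.

Otherwise, let $v\in\mathcal V$ lie in the cone. For $j\in J$ we have $(v_j,(Qv)_j)=c_j\mathbf u_j$, with $c_j=|v_j|+|\mathbf p_j|$. As $Q$ is symmetric, $\sum_j(v_j(Qy)_j-(Qv)_jy_j)=0$. Hence $\partial_v$ acts on the product as $\sum_{j\in J}c_j\nabla_{\mathbf u_j}$. Consider the polynomial
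\[
\prod_{(\nu_j)}\ \sum_{j\in J}c_j(X_j+2\pi\nu_j),
\]
where $\nu_j$ runs over the exponents occurring in $P_{\mathbf u_j}$, with multiplicity. By the Cayley--Hamilton theorem, it lies in the ideal generated by the $P_{\mathbf u_j}(X_j)$. The cofactors are continuous in $\sigma$, since the $P_{\mathbf u_j}$ are monic.

Thus $\prod(\partial_v+2\pi\sum_jc_j\nu_j)$ sends our product to a sum of products with smaller $J$. On Laplace transforms, this operator is multiplication by a constant times $\prod(\lambda\cdot v-\sum_jc_j\nu_j)$. By \eqref{eq:lambda} and the identity $v\cdot Q\mathbf1=\sum_j(\mathbf p_j-\varepsilon_jv_j^-)$, these factors are those of \eqref{eq:factor}.
\end{proof}

\subsection{The case of a regular sum}

\begin{proposition}\label{Prop:Key}
Let $f$ be a regular factorial sum, and let $\ell$ be a sufficiently large prime. There are standard functions $t_1,\dots,t_D$ with the following property. For every $\sigma_0=a_0/r_0>3$ with $r_0\geq3$ and $\ell\nmid a_0$, there are functions $G_i$, continuous near $\sigma_0$, such that
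\[
f(\sigma)=\sum_iG_i(\sigma)\,t_i(-1/\sigma)\qquad\text{for all rational $\sigma$ near $\sigma_0$, including $\sigma_0$.}
\]
\end{proposition}

The point is that the $t_i$ do not depend on $\sigma_0$.

\begin{proof}
\emph{Step 1: reduction to a cube.} Extend $P$ and $l$ to $\Z^m$ through a linear projection onto $V\cap\Z^m$. For $0\leq x<r$ and $x'=r-1-x$ we have
\[
\{x\}!=(-1)^xq^{-x(x+1)/4}(q)_x,\qquad(q)_x^{-1}=r^{-1}(-1)^{x'}q^{-x'(x'+1)/2}(q)_{x'}.
\]
Put $E(x)=\frac14P(x)-\frac14\sum_j\epsilon_jx_j(x_j+1)$. Split the sum according to the parities $\delta\in\{0,1\}^m$, writing $x=2x''+\delta$. We sum over $x',x''\in\{0,\dots,r-1\}^m$, with a factor $(q)_{x_j'}$ when $\epsilon_j\neq0$, subject to constraints $h=0$. The constraints are
\[
h_j=x_j'-x_j\quad(\epsilon_j\geq0),\qquad h_j=x_j'+x_j+1-r\quad(\epsilon_j=-1),
\]
and a basis of the integer linear forms in $x$ that vanish on $V$.

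Let $L$ be a power of $2$ such that $|h|<Lr$ on the cube, for every $r$. For any real number $u_h$, the indicator function of $h=0$ is
\[
\frac{q^{u_hh}}{rL^2}\sum_{m_h=0}^{r-1}\ \sum_{i,i'=0}^{L-1}q^{m_hh}\,e\Bigl(\frac{(i+i'\sigma)h}L\Bigr).
\]
Indeed, the first sum forces $r\mid h$. The other two then force $L\mid h/r$, because $a$ and $r$ are coprime.

The term $-r$ in $h_j$ only produces a periodic function of $(a,r)$ when $u_h$ is rational. So $f$ is a finite sum of standard functions $r^k\phi(a,r)Z_\kappa(1;\sigma)$, multiplied by fixed powers of $q$. Their summation variables are $x',x''$ and the $m_h$, and they share the same $Q$ and $\varepsilon$. The vector $\beta$ has entries in $\Z[\half]$. So does $\alpha$, apart from the term $\sum_hu_h\,dh$.

\emph{Step 2: the vectors satisfying the constraints.} Let $v$ belong to a cone, and suppose that $dh(v)=0$ for all $h$. Then $u_h,i,i'$ contribute nothing to $\alpha\cdot v$ and $\beta\cdot v$. Write $y/2$ for the $x''$-part of $v$, and $m_h$ for its multiplier entries. Then $y\in V$, and the $x'_j$-entry of $v$ is $y_j$ if $\epsilon_j\geq0$ and $-y_j$ if $\epsilon_j=-1$.

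Write the entry of $\mathbf p$ at $x_j''$ as $2p_j''$. Write its entry at $x_j'$ as $p'_j$ if $\epsilon_j\geq0$, and as $-p_j'$ if $\epsilon_j=-1$. Its entries at the multipliers are $dh(v)=0$. Differentiating the quadratic part of the exponent gives $p_j'=\pm m_{h_j}+\epsilon_jy_j^-$, with the minus sign when $\epsilon_j=-1$, and
\begin{equation}\label{eq:lift}
p_j'+p_j''=\tfrac14\partial_jP_2(y)-\half\epsilon_j|y_j|+\sum_hm_h\,\partial_jh,
\end{equation}
where $h$ runs over the equations of $V$. So $(y,p'+p'')$ is a direction of $f$. Conversely, every direction $(y,p)$, together with a splitting $p=p'+p''$ such that $y_jp_j'=y_jp_j''=0$, comes from a unique $v$.

The linear part of the exponent gives
\[
\alpha\cdot v=E_1(y)+\delta\cdot p''+\sum_{\epsilon_j=-1}\bigl(m_{h_j}+\half y_j\bigr),
\]
where $E_1$ is the linear part of $E$. Hence
\begin{equation}\label{eq:W}
W(v)=-\tfrac14P_1(y)+\tfrac14\sum_j\epsilon_j|y_j|+\sum_j(p_j')^-+\sum_j\bigl(2(p_j'')^--\delta_jp_j''\bigr).
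\end{equation}
Each term of the last sum is at most $(p''_j)^-$.

\emph{Step 3: choice of $\mathcal V$.} If a non-zero cone is not contained in the kernel of all the $dh$, choose in it an integer vector $v$ with some $dh(v)\neq0$. Call these vectors \emph{of the first kind}. For large $\ell$, we can choose the $u_h\in\frac1\ell\Z$ so that $\sum_hu_h\,dh(v)\notin\Z$ for all of them.

In any other non-zero cone, start from a non-zero rational vector, with data $(y,p',p'')$. If some $p_j'$ and $p_j''$ have opposite signs, take the vector with $y=0$ whose only non-zero data are $p'_j=\pm1$ and $p_j''=\mp1$, with the same signs as before. Otherwise $(y,p'+p'')$ is a non-zero direction. Replace it by the dominated direction given by regularity, and put each non-zero entry of the new $p$ entirely in one of $p',p''$ where the old entry was non-zero.

In both cases we obtain a non-zero vector $v$ of the same cone, which we call \emph{of the second kind}. By \eqref{eq:W}, we have $W(v)\in\half\Z$ and $W(v)\leq1$. The $x'$-entries of $v$ are integers, so $\beta\cdot v\in\half\Z$. All the entries of $v$ and $\mathbf p$ are in $\half\Z$. For the multipliers of the equations of $V$, this follows from \eqref{eq:lift}: the form $\frac14dP_2(y)$ is half-integral on $V\cap\Z^m$ by \eqref{eq:direction}, hence on $\Z^m$ by our choice of extension.

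\emph{Step 4: no factor vanishes.} Fix $K>C_Q$ so large that $k>0$ in \eqref{eq:factor}, for each of our finitely many $\kappa$ and each $v\in\mathcal V$. This is possible because $v\neq0$, and the choice does not involve $\sigma_0$. Suppose that $(W(v)-n)\sigma_0=k$.

If $v$ is of the first kind, then $k\in\Z[\half]$, whereas $(W(v)-n)a_0$ has $\ell$ in its denominator. This is impossible. If $v$ is of the second kind, then $n$ and $k$ are in $\half\Z$, with $n\geq0$ and $k>0$. So $W(v)-n$ is $\half$ or $1$. It follows that $2\sigma_0\in\Z$, contrary to $r_0\geq3$.

Now multiply \eqref{eq:reciprocity} by the product of the functions $\Delta$ of all the integrals that occur. For rational $\sigma$, both finite sums are entire in $\alpha$. By Proposition \ref{Prop:Poles}, with $\Lambda$ large, the identity extends from small $\Re\lambda$ to our value of $\alpha$. There $\Delta$ is non-zero for $\sigma$ near $\sigma_0$, and we divide by it. This expresses $Z_\kappa(1;\sigma)$, with continuous coefficients, in terms of the $Z_{\kappa^*}(z^l;-1/\sigma)$ with $|l_j|\leq K+C_Q$. Since $r^k=\sigma^{-k}a^k$ and $a$ is the denominator of $-1/\sigma$, the proposition follows.
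\end{proof}

\section{Proof of the main results}\label{Sec:Concl}

\begin{proof}[Proof of Theorem \ref{Thm:Rigidity}]
Suppose that the set $\mathcal R$ of levels in the statement has lower density zero. It contains $r_0$. Choose $Y_n\to\infty$ such that $\delta_n=|\mathcal R\cap[1,Y_n]|/Y_n$ tends to $0$, and put $B_n=\delta_n^{1/2}Y_n$. Then $B_n\to\infty$, and the fractions with denominator in $\mathcal R$ form a negligible set for this sequence.

Write $\xi_0=e(\sigma_0/4)$ with $\sigma_0=a_0/r_0$. We are free to add a multiple of $4r_0$ to $a_0$. Let $\phi(a,r)$ be the indicator function of the conditions $a\equiv a_0\pmod4$ and $r\equiv r_0\pmod N$. Present each $M_i$ as in Lemma \ref{Lemma:Positive}, and $U_\pm$ as the closure of the generator of $B_2$. For a large integer $d$, put
\[
\widetilde F(\sigma)=\phi(a,r)\,\langle U_+(\omega)\rangle^d\,\langle U_-(\omega)\rangle^d\,F(A),
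\]
with the value $0$ where $\phi=0$. By Lemma \ref{Lemma:StateSum} and Proposition \ref{Prop:Regular}, this is $\phi$ times a polynomial in regular factorial sums, whose coefficients are rational functions of $A$ regular at $\xi_0$.

Fix a large prime $\ell$ not dividing $2r_0$. By Proposition \ref{Prop:Key}, there are standard functions $t_1,\dots,t_D$, independent of the choice of $a_0$, such that
\[
\widetilde F(\sigma)=\sum_iG_i(\sigma)\,t_i(-1/\sigma)
\]
near $\sigma_0$, with continuous $G_i$, as soon as $\sigma_0>3$ and $\ell\nmid a_0$. Let $r_1$ be given by Proposition \ref{Prop:Large} for these functions. Choose $a_0>\max(r_1,3r_0)$ prime to $\ell$.

The point $x_0=-r_0/a_0$ has denominator greater than $r_1$. The function $x\mapsto\widetilde F(-1/x)$ vanishes near it outside a negligible set. Hence $\widetilde F(\sigma_0)=0$. As $\langle U_\pm(\omega)\rangle\neq0$, we get $F(\xi_0)=0$, a contradiction.
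\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Let $\xi_0$ have order $6$. It has level $3$ and type $SO_3$, and its Kirby colour is $e_0$. So $\theta_{\xi_0}(M)=1$. Apply Theorem \ref{Thm:Rigidity} to $F(\xi)=\theta_\xi(M)$. The values of $\theta_\xi(M)$ at roots of the same order are Galois conjugate, so they are all non-zero as soon as one of them is.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{Cor:Equal} and \ref{Cor:Boundary}]
For the first, apply Theorem \ref{Thm:Rigidity} to $\theta_\xi(M)-\theta_\xi(M')$. For the second, let $M$ be the connected sum of the components of the double of $X$. By the gluing axiom, $RT_\xi(X)=0$ implies $RT_\xi(M,\emptyset)=0$, so Theorem \ref{Thm:Main} gives the first claim. Evaluating links in the double defines a linear map $S(X)\to\C^{\U}_{\rm a.e.}$, which is therefore non-zero on the empty link.
\end{proof}

\begin{remark}
The example of Remark \ref{Rk:Links} shows that the bound $w\leq1$ cannot be relaxed. There the link adds a factor $q^{\pm(c+1)/2}$ to the sum $\sum_c[c+1]^2$. The direction given by the sphere then has weight $3/2$ instead of $1$, and the factor \eqref{eq:factor} can vanish at level $3$.
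\end{remark}

\end{document}
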